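\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sg}{\mathsf g}
\newcommand{\vep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\Tr}{Tr}
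\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\len}{len}

\begin{document}

\title{Conformal field theory from interacting lattice fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Koo--Saleur formula for weakly interacting lattice fermions in 1+1 dimensions, without assuming integrability. We consider $n$ critical Majorana chains on a ring, coupled by any weak finite-range interaction that is invariant under translations, reflection and $O(n)$, and that is repulsive if $n\geq3$. The entire low-energy spectrum converges, with multiplicities, to that of a conformal field theory with central charge $n/2$. The Fourier modes of the lattice energy density and energy current converge on low-energy states to its Virasoro generators. The limit is the Ising fermion for $n=1$, the massless Thirring model with continuously varying exponents for $n=2$, and the level-one $\mathfrak{so}(n)$ Wess--Zumino--Witten model for $n\geq3$.
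\end{abstract}

\tableofcontents

\section{Introduction}

Critical quantum chains are believed to be governed at low energies by conformal field theories (CFTs). Koo and Saleur \cite{KS} gave this belief a sharp form: in the scaling limit, the Fourier modes of the lattice Hamiltonian density should generate the Virasoro algebra.

Let $H^{(N)}=\sum_{x\in\Z/N\Z}h_x$ be a translation-invariant Hamiltonian of finite range. Let $e_\infty$ be its limiting ground-state energy per site, $v$ its sound velocity, and $j^E_x=i\sum_{x'\leq x<x''}[h_{x'},h_{x''}]$ its energy current. For $k\in\Z$ put
\begin{equation}\label{eq:modes}
H^{(N)}_k=\frac{N}{2\pi v}\sum_xe^{-2\pi ikx/N}(h_x-e_\infty),\qquad
P^{(N)}_k=\frac{N}{2\pi v^2}\sum_xe^{-2\pi ikx/N}j^E_x .
\end{equation}
The \emph{Koo--Saleur (KS) approximants} are
\begin{equation}\label{eq:KS}
L^{(N)}_k=\tfrac12\big(H^{(N)}_k+P^{(N)}_k\big)+\tfrac{c}{24}\delta_{k,0},\qquad
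\overline L^{(N)}_k=\tfrac12\big(H^{(N)}_{-k}-P^{(N)}_{-k}\big)+\tfrac{c}{24}\delta_{k,0}.
\end{equation}
The conjecture is that their restrictions to low-energy states converge to two commuting Virasoro algebras with central charge $c$.

Osborne and Stottmeister \cite{OS} proved this for free fermions, following work of Zini and Wang \cite{ZW} on the Ising chain. Those proofs use that $h_x$ is quadratic, so that everything reduces to one-particle operators. The formula is meant to apply far more widely. Milsted and Vidal \cite{MV} made its validity for generic chains the central assumption of their method for extracting conformal data, and tested it numerically on a non-integrable model. For such a model the eigenvectors are unknown, and the operators \eqref{eq:modes} have norm of order $N^2$. Even the boundedness of their low-energy matrix elements is not evident. Here we prove the conjecture for all sufficiently weak interactions in a natural symmetry class.

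\subsection{Main results}

Let $\gamma^a_x$, with $x\in\Z$ and $1\leq a\leq n$, be self-adjoint and satisfy $\{\gamma^a_x,\gamma^{a'}_{x'}\}=\delta_{aa'}\delta_{xx'}$. A dot denotes the sum over the flavor $a$. We consider
\begin{equation}\label{eq:model}
h_x=-\tfrac i2\,\gamma_x\cdot\gamma_{x+1}+\lambda w_x ,
\end{equation}
where $w_x$ is the translate of a self-adjoint polynomial $w=w_0$ in the generators. We call $w$ \emph{admissible} if it is $O(n)$-invariant and the reflection $\gamma_x\mapsto(-1)^x\gamma_{-x}$ maps $w_0$ to $w_{-1}$. The hopping term has both properties. We take $N$ even and impose $\gamma_{x+N}=-\gamma_x$ (Neveu--Schwarz, NS) or $\gamma_{x+N}=\gamma_x$ (Ramond, R). The Hilbert space $\cH_N$ is the irreducible representation of these generators.

One number extracted from $w$ plays a role. Expand $w$ in Wick monomials with respect to the free ground state on $\Z$. In the quartic part, replace $\gamma_x$ by $\psi_++(-1)^x\psi_-$, with constant Grassmann vectors $\psi_\pm$. By $O(n)$-invariance the result is
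\[
g(w)\,(i\psi_+\cdot\psi_-)^2
\]
with $g(w)$ real. We put $g(w)=0$ for $n=1$. The interaction is \emph{repulsive} if $\lambda g(w)>0$.

For $n=1$, the choice $w=\gamma_{-1}\gamma_0\gamma_1\gamma_2$ is the fermionic form of the self-dual ANNNI chain, the non-integrable example of \cite{MV}. For $n\geq2$, the interaction $w=(i\gamma_0\cdot\gamma_1)^2$ has $g(w)=4$. For $n=2$ it gives the XXZ chain, to which any admissible couplings of longer range may be added.

The limits are the following CFTs with $c=n/2$, see \cite{DMS}.
\begin{itemize}
\item For $n\neq2$, $\cH$ is the Fock space of $n$ right-moving and $n$ left-moving Majorana fields with the given boundary condition. It carries Virasoro generators $L_k,\overline L_k$ and level-one $\mathfrak{so}(n)$ currents $J^{aa'}_k,\overline J^{aa'}_k$.
\item For $n=2$ and a parameter $K>0$, there are two commuting currents $J=J^{12}$ and $\overline J=\overline J^{12}$ with $[J_k,J_l]=[\overline J_k,\overline J_l]=Kk\delta_{k+l,0}$. The space $\cH$ is the direct sum of the Fock modules with
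\begin{equation}\label{eq:charges}
J_0=\tfrac12(Q+Kq),\qquad \overline J_0=\tfrac12(Q-Kq),\qquad Q,q\in\Z,
\end{equation}
where $Q+q$ is even for NS and odd for R. The Virasoro generators are $L_k=\frac1{2K}\sum_l:\!J_{k-l}J_l\!:$ and likewise $\overline L_k$. This is the massless Thirring model, or Luttinger liquid \cite{Hal}.
\end{itemize}
In both cases we write $H=L_0+\overline L_0-c/12$.

\begin{letterthm}[Convergence of the spectrum]\label{thm:A}
Let $n\geq1$ and let $w$ be admissible. There is $\lambda_0>0$ such that the following holds for $|\lambda|\leq\lambda_0$, provided the interaction is repulsive when $n\geq3$. There are $v=1+O(\lambda)$ and, for $n=2$,
\[
K=1+\lambda g(w)/\pi+O(\lambda^2)
\]
such that, for either boundary condition and every $j$, the $j$-th eigenvalue of $H^{(N)}_0$ converges to the $j$-th eigenvalue of $H$. Eigenvalues are counted with multiplicity.
\end{letterthm}

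Let $\one_E$ and $\one^{(N)}_E$ be the spectral projections of $H$ and $H^{(N)}_0$ onto $(-\infty,E]$. We always take $E$ outside the spectrum of $H$. The next statement is our main result.

\begin{letterthm}[Convergence of the Koo--Saleur approximants]\label{thm:B}
Under the assumptions of Theorem \ref{thm:A}, there are $E_N\to\infty$ and isometries $I_N:\one_{E_N}\cH\to\cH_N$ with the following properties. For each $E$ and all large $N$, $I_N$ maps $\one_E\cH$ onto $\one^{(N)}_E\cH_N$. For all $k\in\Z$ and all finite-energy vectors $\phi,\phi'$,
\[
\lim_{N\to\infty}\langle I_N\phi,L^{(N)}_kI_N\phi'\rangle=\langle\phi,L_k\phi'\rangle,\qquad
\lim_{N\to\infty}\langle I_N\phi,\overline L^{(N)}_kI_N\phi'\rangle=\langle\phi,\overline L_k\phi'\rangle .
\]
\end{letterthm}

The approximants are exactly those of \eqref{eq:KS}. No counterterm is added to the density, and the only constants that depend on the interaction are $e_\infty$ and $v$.

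\begin{letterthm}[Currents and conformal transformations]\label{thm:C}
The isometries $I_N$ can be chosen such that, in the sense of Theorem \ref{thm:B},
\[
\sum_xe^{-2\pi ikx/N}\,i\gamma^a_x\gamma^{a'}_x\longrightarrow J^{aa'}_k+\overline J^{aa'}_{-k}\qquad(a<a').
\]
For a real trigonometric polynomial $f$, let $L(f)=\sum_k\hat f_kL_k$ and $L^{(N)}_E(f)=\sum_k\hat f_k\one^{(N)}_EL^{(N)}_k\one^{(N)}_E$. Then
\[
\lim_{E\to\infty}\lim_{N\to\infty}\Big\langle I_N\phi,\prod_{j=1}^se^{iL^{(N)}_E(f_j)}I_N\phi'\Big\rangle=\Big\langle\phi,\prod_{j=1}^se^{iL(f_j)}\phi'\Big\rangle .
\]
The same holds for products of the generators themselves, and with $\overline L$ in any of the factors.
\end{letterthm}

The proof has three ingredients. First, a convergent renormalization group carries the interaction to a rotation-invariant fixed point. Second, we follow \emph{all} local observables along this flow. Modulo the equations of motion, the $O(n)$-invariant ones have at most three independent limits. We identify these with the two components of the stress tensor and the product of the two chiral currents. Third, the zero mode of the energy density is the Hamiltonian itself. This fixes the three coefficients of $h_x$ and excludes any divergent renormalization. In particular, we never have to sum the perturbation series for $h_x$.

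\subsection{Comparison with other approaches}

The rigorous results on the KS formula that we know of concern quadratic Hamiltonians \cite{GRS,ZW,OS}. For the XXZ chain there is extensive evidence from the Bethe ansatz \cite{KS,GJS}. For non-integrable chains the evidence is numerical \cite{MV}; see \cite{WZV} for the analogous question about currents.

Our notion of convergence is the double limit of \cite{KS}, called scaling-weak convergence in \cite{GJS}. It is weaker than the strong convergence that \cite{OS} obtains for modified approximants in the free case. For interacting chains, \cite{GJS} found that commutators have the wrong central term unless the intermediate states are restricted to low energy. The other limitations of our result are the symmetry class and the smallness of $\lambda$.

Our analytic tools come from the constructive fermionic renormalization group \cite{GK,BGPS,GMR}. That method has produced the correlation functions of Luttinger liquids and of the Thirring model \cite{BM,BFM}, the energy correlations of non-integrable Ising models \cite{GGM}, and the value $c=\frac12$ in the finite-size correction to their free energy \cite{GM}. The vanishing of the Thirring beta function is due to \cite{BGPS,BM}. We include a short proof adapted to our scheme, because we also need the exact dimension of the currents. Like \cite{BM}, it rests on the chiral anomaly. It uses the Wilsonian form of symmetry generators reviewed in \cite{IIS}.

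Recent work establishes conformal invariance for the six-vertex height function \cite{DKLM,ADHLM} and for spin and energy correlations of weakly perturbed Ising models \cite{OAI}. These are statements about other observables of classical models, and we do not use them.

\subsection{Outline of the article}

Section \ref{sec:grass} recalls the Grassmann representation and the basic estimate. Section \ref{sec:rg} constructs the renormalization group flow in the plane. Section \ref{sec:scaling} transfers it to tori and constructs the scaling fields and the limit Hilbert space. Section \ref{sec:conf} identifies the limit and proves Theorems \ref{thm:A}--\ref{thm:C}.

\section{Lattice fermions and Grassmann integrals}\label{sec:grass}

\subsection{Grassmann functionals}

Points of Euclidean spacetime are $y=(y_0,y_1)$, with time first, and momenta are $p=(p_0,p_1)$. A \emph{functional} of a Grassmann field $\psi$ is a series
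\[
F=\sum_{d\text{ even}}\int F_d(dy^1,\dots,dy^d)\,\psi(y^1)\cdots\psi(y^d)
\]
whose kernels are antisymmetric complex measures. Component indices are suppressed and are summed in all norms. For $n=2$ we use the flavor basis $(\psi^1\pm i\psi^2)/\sqrt2$ in the norms.

For a finite set $Y$, let $\len(Y)$ be the length of the shortest connected set containing it, and put $\varpi(Y)=\exp\sqrt{\len(Y)}$. Then
\begin{equation}\label{eq:weight}
\varpi(Y\cup Y')\leq\varpi(Y)\varpi(Y')e^{\sqrt{|y-y'|}}\qquad(y\in Y,\ y'\in Y').
\end{equation}
An \emph{extensive} functional $V$ has no constant term and is invariant under time translations and under the spatial translation by $2$. A functional $A$ may instead be \emph{anchored} at a point $y$, by default the origin. With $Y=\{y^1,\dots,y^d\}$, the respective norms are
\[
\|V\|_r=\sum_dr^d\sup_{y}\int_{|y^1-y|\leq1}\varpi(Y)\,|V_d|,\qquad
\|A\|_r=\sum_dr^d\int\varpi(Y\cup\{y\})\,|A_d| .
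\]
If there are several anchors, all of them enter the weight. On a torus we also use the \emph{plain norm} $|F|_r$, which is the first norm without the weight. Translation by $y$ is denoted by $\tau_y$.

\subsection{Gaussian integration}

For an antisymmetric covariance $\Gamma$, let $(\mu_\Gamma F)(\psi)$ be the Gaussian expectation of $F(\psi+\psi')$ over $\psi'$. Let $\mu_\Gamma[F]$ be its value at $\psi=0$. The truncated expectations are defined by $\log\mu_\Gamma e^F=\sum_{s\geq1}\mu^T_\Gamma(F,\dots,F)/s!$.

We say that $\Gamma$ has \emph{Pfaffian constant} $\kappa$ if $|\Pf(t_{ij}\Gamma(y^i,y^j))_{i,j\leq d}|\leq\kappa^d$ for all $d$, all points, and all real positive semidefinite matrices $t$ with unit diagonal. Since $\Pf^2=\det$, Gram's inequality gives such a constant whenever $\Gamma(y,y')$ is an inner product of bounded vectors. In particular, $\kappa^2$ is bounded by a constant times the $L^1$ norm of the symbol of $\Gamma$. The expansion of $\Pf(A+B)$ in complementary minors shows that Pfaffian constants add when covariances are added.

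We use the Battle--Brydges--Federbush formula in its Pfaffian form \cite[Eq.~(3.7)]{GGM}. The truncated expectation of $s$ monomials in $\psi'$ equals
\begin{equation}\label{eq:tree}
\sum_T\pm\prod_{(f,f')\in T}\Gamma(f,f')\int dP_T(t)\,\Pf\big(t_{i(f)i(f')}\Gamma(f,f')\big)_{f,f'\notin T}.
\end{equation}
Here $f$ labels the fields and $i(f)$ is the monomial containing $f$. The sum runs over sets $T$ of $s-1$ disjoint pairs of fields that join the monomials into a tree. Each $P_T$ is a probability measure on positive semidefinite matrices with unit diagonal. The signs and the measures do not depend on $\Gamma$.

\begin{lemma}[Single-scale estimate]\label{lem:single}
Suppose that $|\Gamma(y,y')|\leq C_\Gamma e^{-2\sqrt{|y-y'|}}$, that $\Gamma$ has Pfaffian constant $\kappa$, and that $r\geq8\kappa$. Then
\[
\|\mu^T_\Gamma(F_1,\dots,F_s)\|_{r/2}\leq s!\,C^s\prod_i\|F_i\|_r,\qquad
\|\mu_\Gamma F-F\|_{r/2}\leq C_0\frac\kappa r\|F\|_r ,
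\]
where $C=C(C_\Gamma,r)$ and $C_0$ is absolute. If some $F_i$ are anchored, the result is anchored at all their anchors. Otherwise its constant term is bounded in the same way per unit area. The estimates also hold on tori, with or without weights. They remain true if the points of the contracted fields are included in the weight on the left.
\end{lemma}

\begin{proof}
Insert \eqref{eq:tree} and distribute the weight over the vertices and lines of the tree by \eqref{eq:weight}. Root the tree at an anchored vertex, or at the vertex that carries the field $y^1$. Integrate from the leaves towards the root. Each line costs the sum over unit cells of $\sup|\Gamma|e^{\sqrt{|y|}}$, which is finite.

There are $(s-2)!/\prod_i(c_i-1)!$ trees with coordination numbers $c_i$. At a vertex of degree $d$, the fields of the $c$ tree lines can be chosen in $d!/(d-c)!$ ways. Each remaining field is either external or in the Pfaffian, which costs at most $r/2+\kappa\leq3r/4$. Finally,
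\[
\sum_{c\geq1}\frac{d!}{(c-1)!\,(d-c)!}\Big(\frac{3r}4\Big)^{d-c}\Big(\frac r8\Big)^{c-1}=d\Big(\frac{7r}8\Big)^{d-1}\leq C_0r^{d-1},
\]
and the inserted factors multiply to $(r/8)^{s-2}$. This proves the first bound, even with $\kappa$ replaced by $2\kappa$. The second follows from $(r/2+\kappa)^d-(r/2)^d\leq d\kappa(3r/4)^{d-1}$.
\end{proof}

\subsection{The Euclidean representation}

Put $v=(1+u)^{-1}$, where the small real number $u$ will be chosen in Proposition \ref{prop:flow}. Let $\Lambda$ be the torus of spatial length $N$ and temporal length $\ell=tN/2\pi$, where $0<t\leq2\pi$. The fields are antiperiodic in time.

For $n=2$, put $\rho_x=i\gamma^1_x\gamma^2_x$ and $Q=\sum_x\rho_x$. In this case we also allow the two antiperiodic boundary conditions to be twisted by flavor rotations, with angle $\theta_0\in[-1,1]$ in time and $\theta_1\in\R$ in space. The Ramond sector is $\theta_1=\pi$. In every case the allowed frequencies satisfy
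\begin{equation}\label{eq:freq}
|p_0|\geq2/\ell .
\end{equation}
We write $Z_N(t,\theta)=\Tr(e^{i\theta_0Q}e^{-tH^{(N)}_0})$, omitting the twists if $n\neq2$.

Write each local observable as a sum of products of distinct generators, and read it as a Grassmann polynomial in $\gamma(y)$, $y\in\R\times\Z$. Let $G$ have the symbol $(ip_0+\sin p_1)^{-1}$, and put
\[
V_{-1}=-\int dy_0\sum_x\Big(-\tfrac{iu}2\,\gamma_x\cdot\gamma_{x+1}+(1+u)\lambda w_x\Big),
\]
omitting constants. By the Dyson series and Wick's rule, $\mu_G[e^{V_{-1}}]$ on $\Lambda$ is the ratio of the partition functions of $H^{(N)}/v$ and of the free chain. Time-ordered correlation functions of local observables at separated points are given by $\mu_G[e^{V_{-1}}A_1\cdots A_s]/\mu_G[e^{V_{-1}}]$. On a torus, covariances are always understood to be periodized according to the boundary conditions.

Fix a radial function $0\leq\chi\leq1$ of Gevrey class $3/2$, equal to $1$ for $|p|\leq\frac12$ and to $0$ for $|p|\geq1$. Compactly supported symbols of this class have Fourier transforms that decay like $e^{-c|y|^{2/3}}$. Fix a large integer $b$, and let $\Gamma_{-1}$ have the symbol
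\[
\frac{1-\chi(bp)-\chi(b(p-(0,\pi)))}{ip_0+\sin p_1}.
\]

\begin{lemma}[The ultraviolet covariance]\label{lem:uv}
The covariance $\Gamma_{-1}$ satisfies the assumptions of Lemma \ref{lem:single}, on the plane and uniformly on tori with $\ell\geq1$.
\end{lemma}

\begin{proof}
All derivatives of positive order of the symbol are integrable, with Gevrey bounds. This gives the decay at large distances. Now let $\Gamma^\circ(y)=\frac12\operatorname{sgn}(y_0)e^{-|y_0|}\delta_{y_1,0}$. The symbol of $\Gamma_{-1}-\Gamma^\circ$ is $O((1+p_0^2)^{-1})$, so this difference is bounded and has a Pfaffian constant.

For decreasing times, a Pfaffian of $(t_{ij}\Gamma^\circ(y^i-y^j))$ is a Fock vacuum expectation
\[
\langle\Omega,c_1e^{-(y^1_0-y^2_0)\hat N}c_2\cdots c_d\,\Omega\rangle ,
\]
where $\hat N$ is the number operator and the $c_i$ are Majorana operators of norm $2^{-1/2}$. Fields at equal times are antisymmetrized. The Pfaffian is therefore at most $1$ in modulus; see \cite{PS} for bounds of this kind.

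For times in $[0,\ell)$, periodization adds to $\Gamma^\circ$ bounded multiples of $e^{-y_0}e^{-(\ell-y_0')}\delta_{y_1,y_1'}$ and of its transpose. These are of Gram form.
\end{proof}

\section{The renormalization group}\label{sec:rg}

From now on $\psi=(\psi^a_\omega)$ is a continuum field with chirality $\omega=\pm$. Constants $C_0$, and those implied by $O(\vep)$, depend only on $n$ and $\chi$. Other constants may depend on $b$, $r$ and $w$. We fix a small $\vep$, then a large $b$, then a large $r$, and finally take the interaction small. We write $\|\cdot\|=\|\cdot\|_r$.

\subsection{Rescaling}

Let $\hat\varphi(p)=\chi(p/4)$ and define
\[
(SF)(\psi)=F\big(b^{-1/2}(\varphi*\psi)(\,\cdot\,/b)\big).
\]
The convolution does not affect fields with momenta in the support of $\chi$. Local monomials are always understood to be built from $\varphi*\psi$. A monomial with $d$ fields and $j$ derivatives has \emph{dimension} $d/2+j$.

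For anchored $A$, expand all fields around the anchor, and let $\pi_\Delta A$ be the part of dimension $\Delta\in\{0,1,2\}$. For extensive $V$, let $\Av V$ be its average over translations. Write $\Av V=\int\tau_yA\,dy$ by anchoring at the first field, and put $\pi_\Delta V=\int\tau_y\pi_\Delta A\,dy$. Since $\hat\varphi=1$ near $0$ and $\hat\varphi(p)\hat\varphi(p/b)=\hat\varphi(p)$, the $\pi_\Delta$ are projections that commute with $S$. On their ranges, $S$ equals $b^{-\Delta}$ in the anchored case and $b^{2-\Delta}$ in the extensive case.

\begin{lemma}[Power counting]\label{lem:power}
The projections $\pi_\Delta$ have norm at most $C_0$, and
\[
\|S(1-\pi_0-\dots-\pi_\Delta)A\|_r\leq C_0b^{-\Delta-1}\|A\|_{r/2},\qquad
\|S(1-\pi_1-\pi_2)V\|_r\leq C_0b^{-1}\|V\|_{r/2}.
\]
Moreover, $S$ is bounded from the norm with radius $r/4$ and weight $\varpi^{1/2}$ to the norm with radius $2r$ and weight $\varpi^2$. So are the derivatives of $\tau_yS$ with respect to $y$. On tori, $S$ is bounded from $|\cdot|_{r/4}$ to $|\cdot|_r$.
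\end{lemma}

\begin{proof}
By \eqref{eq:weight}, the norm of $S$ in degree $d$ is at most $(C_0b^{-1/2})^d$, with an additional factor $C_0b^2$ in the extensive case. This settles $d\geq6$. It also gives the last three assertions, because lengths are divided by $b$.

For $d=2,4$, apply Taylor's formula to $\prod_i\varphi(y^i/b-\,\cdot\,)$. A remainder of order $j$ gains a factor $(\len/b)^j$, and $(\len/b)^je^{\sqrt{\len/b}}\leq C_0b^{-j}e^{\sqrt{\len}}$ for $j\leq2$. This proves the claims for $A$ and for $\Av V$. Finally, $V-\Av V=(1-\Av)^2V$ is an average of second differences with steps at most $2$. After rescaling these act on $\varphi$ and gain $C_0b^{-2}$.
\end{proof}

\subsection{One renormalization step}

At scale $m\geq0$, the lattice spacing is $a_m=b^{-m-1}$ and the covariance $C_m$ has the symbol
\[
\frac{\chi(p)}{D^{(m)}_\omega(p)},\qquad D^{(m)}_\omega(p)=ip_0+\omega a_m^{-1}\sin(a_mp_1).
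\]
We allow $m=\infty$, with $D_\omega=ip_0+\omega p_1$.

Let $\sigma$ be the sign change of $\psi_-$, so that the lattice translation acts as $\sigma\tau_{(0,a_m)}$. Let $\cB_m$ be the real Banach space of extensive functionals invariant under
\begin{itemize}
\item the lattice translation and $O(n)$;
\item the reflection $\psi_\omega(y_0,y_1)\mapsto\psi_{-\omega}(y_0,-y_1)$;
\item Hermitian conjugation, which is antilinear, reverses products and sends $y_0$ to $-y_0$.
\end{itemize}
Let $\cB_\infty\subset\bigcap_m\cB_m$ consist of those that are also invariant under all translations and rotations. Rotations act on the spinors $\psi_\pm$ so as to preserve $\psi_\omega\cdot D_\omega\psi_\omega$. For $n=2$ we require in addition invariance under flavor rotations of $\psi_-$ alone. Averaging over these symmetries gives a projection $\Pi:\cB_m\to\cB_\infty$ of norm one.

For $V\in\cB_m$, the average $\Av V$ is even under $\sigma$. The only $O(n)$-invariant monomial of dimension one is $\psi_+\cdot\psi_-$, which is odd. Hence $\pi_1V=0$. The remaining symmetries force $\pi_2V$ to be a real combination of
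\[
e_0=-\tfrac12\sum_\omega\int\psi_\omega\cdot D_\omega\psi_\omega,\qquad
e_1=-\tfrac12\sum_\omega\int\psi_\omega\cdot D_{-\omega}\psi_\omega,\qquad
e_2=\int(\psi_+\cdot\psi_-)^2 .
\]
We write $\pi_2V=z(V)e_0+\sP_1V+\sP_2V$ accordingly. The projection $\Pi$ fixes $e_0$ and $e_2$ and annihilates $e_1$. For $n=1$ we have $e_2=0$.

Let $e^{(m)}_0$ be $e_0$ with $D^{(m)}$ in place of $D$. Given $V$, put $z=z(V)$ and $\tilde V=V-ze^{(m)}_0$. Absorbing $ze^{(m)}_0$ into the Gaussian integral changes the covariance to
\begin{equation}\label{eq:split}
\frac{\chi}{(1+z\chi)D^{(m)}}=\Gamma+\frac{\chi(b\,\cdot)}{(1+z)D^{(m)}} .
\end{equation}
This defines $\Gamma$. Its symbol is a Gevrey function supported in an annulus, so Lemma \ref{lem:single} applies with $\kappa$ independent of $m$ and $r$. Let $S_z$ be $S$ composed with $\psi\mapsto(1+z)^{-1/2}\psi$. We define
\begin{equation}\label{eq:step}
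R_m(V)=S_z\log\mu_\Gamma e^{\tilde V},\qquad
\cL_{m,V}F=S_z\frac{\mu_\Gamma(Fe^{\tilde V})}{\mu_\Gamma e^{\tilde V}}
\end{equation}
by their series of truncated expectations, dropping extensive constants. The map $R_m$ is analytic near $0$. It sends $\cB_m$ to $\cB_{m+1}$, and $R_\infty$ preserves $\cB_\infty$.

The initial step $m=-1$ is defined in the same way. There $z=0$, $\Gamma=\Gamma_{-1}$, and $S$ is replaced by the substitution
\[
\gamma(y)=b^{-1/2}\big((\varphi*\psi_+)(y/b)+(-1)^{y_1}(\varphi*\psi_-)(y/b)\big).
\]

We measure the quartic coupling after Wick ordering, by setting $\sg_m(V)e_2=\sP_2\mu_{C_m}V$. For $n=1$ we put $\sg_m=0$. At $z=0$ we have $\mu_{C_{m+1}}S\mu_\Gamma=S\mu_{C_m}$. Therefore
\begin{equation}\label{eq:wick}
\sg_{m+1}(R_m(V))-\sg_m(V)=O(\|V\|^2).
\end{equation}
With our order of choosing the constants, Lemmata \ref{lem:single} and \ref{lem:power} give the following bounds on $\cB_m$ for small $V$:
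\begin{equation}\label{eq:lin}
\begin{aligned}
\|R_m'(V)-\sP_1-\sP_2\|&\leq\vep,&\qquad\|R_m'(V)-R_\infty'(V)\|&\leq\vep4^{-m},\\
\|e_2\sg_m-\sP_2\|&\leq\vep,&\|e_2(\sg_m-\sg_\infty)\|&\leq\vep4^{-m}.
\end{aligned}
\end{equation}
Indeed, the remainder in Lemma \ref{lem:power} is $O(1/b)$, self-contractions are $O(1/r)$ at fixed $b$, and all other terms are $O(\|V\|)$. For the right column, use that the step is analytic in $\Gamma$ and in $e_0^{(m)}$, and that $D^{(m)}-D=O(a_m^2|p|^3)$. For the same reasons, $\cL_{m,V}-S$ is as small as we wish. In particular $\|\cL_{m,V}\|\leq2$ on anchored functionals.

\subsection{The beta function}

In this subsection we drop the index $m=\infty$. The monomial $e_2$ has no self-contractions, so $R'(0)e_2=e_2$. By \eqref{eq:wick} and \eqref{eq:lin}, $R'(0)$ is a strict contraction on $\ker\sg\cap\cB_\infty$. The implicit function theorem gives analytic functions $V_*(g)=ge_2+O(g^2)\in\cB_\infty$ and $\beta(g)=O(g^2)$ such that
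\[
\sg(V_*(g))=g,\qquad R(V_*(g))=V_*(g)+\beta(g)e_2 .
\]
For $n=1$ we put $V_*=0$ and $\beta=0$.

\begin{lemma}[Marginal irrelevance]\label{lem:beta3}
For $n\geq2$ we have $\beta(g)=-\frac{(n-2)\log b}{\pi}g^2+O(g^3)$.
\end{lemma}

\begin{proof}
By \eqref{eq:wick}, we may compute the second order from $V=ge_2$. Let $C^<$ have the symbol $\chi(b\,\cdot)/D$. We need the local quartic part of $\frac12g^2(\mu_C-\mu_{C^<})(e_2^2)$. It has two lines between the vertices, and only lines of opposite chirality contribute.

Put $A^{ij}_\omega=\psi^i_\omega\psi^j_\omega$, so that $(\psi_+\cdot\psi_-)^2=-\sum A_+^{ij}A_-^{ij}$. One contraction in $A^{ij}_\omega(y)A^{kl}_\omega(0)$ has the local part
\[
C_\omega(y)\big(\delta^{jk}A^{il}_\omega-\delta^{jl}A^{ik}_\omega-\delta^{ik}A^{jl}_\omega+\delta^{il}A^{jk}_\omega\big).
\]
The product for $\omega=\pm$, summed over flavors, is $-4(n-2)C_+C_-(\psi_+\cdot\psi_-)^2$. Finally,
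\[
\int(C_+C_--C^<_+C^<_-)\,dy=\int\frac{\chi(p)^2-\chi(bp)^2}{|p|^2}\frac{dp}{(2\pi)^2}=\frac{\log b}{2\pi}.\qedhere
\]
\end{proof}

For $n=2$, write $\psi_\omega,\bar\psi_\omega$ for $(\psi^1_\omega\pm i\psi^2_\omega)/\sqrt2$. Elements of $\cB_\infty$ conserve the charge of each chirality separately. Let $\mathcal C$ be the space of translation-invariant functionals that conserve both charges and transform under rotations like $e_+=\int\bar\psi_+\psi_+$. Then $\pi_1\mathcal C$ is spanned by $e_+$, and $b^{-1}\cL_V=\pi_1+O(\vep)$ on $\mathcal C$. Thus $b^{-1}\cL_{V_*(g)}$ has a simple eigenvalue $\zeta(g)$ near $1$, and the rest of its spectrum is near $0$.

\begin{prop}[The line of fixed points]\label{prop:line}
For $n=2$ and small $g$, we have $\beta(g)=0$ and $\zeta(g)=1$.
\end{prop}

\begin{proof}
We construct two elements of $\mathcal C$ that are transported by the flow, by shifting the momenta of either chirality. Their ratio is then an invariant of the flow.

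Write $F\simeq F'$ if the Fourier kernels agree when all momenta lie in the disc $|p|<2$. The map $\cL_V$ annihilates functionals $F\simeq0$. Only the values of symbols on this disc will matter, and we cut them off smoothly outside it.

\emph{Step 1: a family of operators.} Fix $\omega$ and put $D=D_\omega$. Let a dot on a symbol denote $\partial_{p_0}+i\partial_{p_1}$. We use four operators that involve only the chirality $\omega$:
\begin{itemize}
\item $\mathsf T$ generates the shift of all momenta in the direction $(1,i)$. On a charge-conserving kernel it is multiplication by a linear function of the differences of the points.
\item $\mathsf Q_f$ is multiplication by the quadratic form $-\int\bar\psi_\omega f\psi_\omega$ with symbol $f$.
\item $\mathsf N_f$ is the derivation that multiplies the modes of $\psi_\omega$ and $\bar\psi_\omega$ with momentum $p$ by $f(p)$.
\item $\mathsf A_f=\frac d{ds}\mu_{sf}|_{s=0}$.
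\end{itemize}
For $X=\mathsf T+\mathsf A_{\alpha_1}+\mathsf N_{\alpha_2}+\mathsf Q_{\alpha_3}$, put $X[V]=e^{-V}Xe^V$ modulo constants. This is a polynomial of degree two in $V$. It has finite norm for $V$ in the range of $S$, by Lemma \ref{lem:power}.

Modulo constants, this family of operators is closed under conjugation by $e^{\mathsf Q_f}$ and by $\mu_\Gamma$. The coefficients can be read off from quadratic $V$. On the symbol $f$ of such a $V$, the map $X[\cdot]$ acts as $\dot f-\alpha_1f^2+2\alpha_2f+\alpha_3$, and $\mu_\Gamma$ acts as $f\mapsto f/(1+\Gamma f)$. One finds the coefficients
\begin{align}
e^{\mathsf Q_f}Xe^{-\mathsf Q_f}&:\quad\big(\alpha_1,\ \alpha_2+\alpha_1f,\ \alpha_3-\dot f-2\alpha_2f-\alpha_1f^2\big),\label{eq:conjQ}\\
\mu_\Gamma X\mu_{-\Gamma}&:\quad\big(\alpha_1-\dot\Gamma+2\alpha_2\Gamma-\alpha_3\Gamma^2,\ \alpha_2-\alpha_3\Gamma,\ \alpha_3\big).\label{eq:conjG}
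\end{align}
Let $X_\omega$ be the result of applying \eqref{eq:conjG}, with covariance $(1-\chi)/D$, to $(0,0,\dot D)$. Its coefficients are
\begin{equation}\label{eq:X}
\alpha_1=\frac{\dot\chi}D+\frac{\chi(1-\chi)\dot D}{D^2},\qquad\alpha_2=-\frac{(1-\chi)\dot D}D,\qquad\alpha_3=\dot D .
\end{equation}
They are smooth at $p=0$.

\emph{Step 2: covariance.} For $V=V_*(g)$ we claim that
\begin{equation}\label{eq:cov}
\cL_VX_\omega[V]\simeq b\,X_\omega[R(V)].
\end{equation}
Apply \eqref{eq:conjQ} with $f=-zD$ to $X_\omega$, and then \eqref{eq:conjG} with $\Gamma$ from \eqref{eq:split}. Call the result $X'$. The left side of \eqref{eq:cov} equals $S_zX'[\log\mu_\Gamma e^{\tilde V}]$. This identity holds order by order in $\tilde V$, and the series converge.

For $|p|<\frac12$ we have $\chi=1$. There the first conjugation gives $(0,0,(1+z)\dot D)$, and $\Gamma=(1-\chi(b\,\cdot))/((1+z)D)$. So the coefficients of $X'$ are \eqref{eq:X} with $\chi$ and $D$ replaced by $\chi(b\,\cdot)$ and $(1+z)D$.

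For $|p|\geq\frac12$ the rescaled external field vanishes, so only $\alpha_1'$ matters. There $\Gamma=\chi/((1+z\chi)D)$, and substitution gives
\[
\alpha_1'=\frac{\chi\dot D}{(1+z\chi)^2D^2}\big[(1-\chi)+(1+z\chi)-2(1-\chi)-(1+z)\chi\big]=0 .
\]
This again agrees with \eqref{eq:X} for the cutoff $\chi(b\,\cdot)$. Rescaling the momenta produces the factor $b$ and proves \eqref{eq:cov}.

\emph{Step 3: the anomaly.} We have $\dot D_+=2i$ and $\dot D_-=0$. Thus $X_+[0]\simeq c_+e_+$ with $c_+\neq0$, and $X_-[0]=0$. Both $X_\pm[V]$ transform under rotations like the vector $(1,i)$, so both lie in $\mathcal C$.

The derivative of $X_-[V]$ at $V=0$ in the direction $e_2$ is $(\mathsf T+\mathsf A_{\dot\chi/D_-})e_2$. We have $\mathsf Te_2\simeq0$. Moreover, $e_2$ is a nonzero multiple of $\int\bar\psi_+\psi_+\bar\psi_-\psi_-$, and
\[
\int\frac{\dot\chi}{D_-}\,dp=-i\int\frac{\chi'(|p|)}{|p|}\,dp=2\pi i .
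\]
Hence this derivative is $\simeq c_-e_+$ with $c_-\neq0$.

Let $\xi$ be the left eigenvector of $b^{-1}\cL_V$ for $\zeta$, normalized by $\xi(e_+)=1$. It is bounded uniformly in $g$, and it annihilates functionals $F\simeq0$. Applying it to \eqref{eq:cov} gives
\[
(\zeta-1)\,\xi(X_\omega[V])=\xi\big(X_\omega[V+\beta e_2]-X_\omega[V]\big).
\]
For $\omega=+$ this says $\zeta-1=O(\beta)$. For $\omega=-$ it then says $O(g\beta)=(c_-+O(g))\beta$. Hence $\beta=0$ and $\zeta=1$.
\end{proof}

\subsection{Convergence of the flow}

\begin{prop}[Convergence to a fixed point]\label{prop:flow}
Under the assumptions of Theorem \ref{thm:A}, there is $u=O(\lambda)$ such that $V_{m+1}=R_m(V_m)$ is defined for all $m\geq-1$, satisfies $\|V_m\|\leq C|\lambda|$, and converges to a fixed point $V_*\in\cB_\infty$. For $n\neq2$ we have $V_*=0$. For $n=2$ we have $V_*=V_*(g_*)$ with $g_*=\lambda g(w)+O(\lambda^2)$, and $\|V_m-V_*\|\leq C|\lambda|2^{-m}$.
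\end{prop}

\begin{proof}
We may assume $\lambda\neq0$. Put $\eta=B|\lambda|$ with $B$ large, and let $|u|\leq4\eta/\|e_1\|$. Define
\[
Y_m=(1-\Pi)V_m,\quad\sP_1Y_m=\delta_m\frac{e_1}{\|e_1\|},\quad g_m=\sg_m(V_m),\quad U_m=\Pi V_m-V_*(g_m).
\]
The part of $V_0$ that is linear in $u$ is $\frac u2(e_0-e_1)$, up to a relative error $O(b^{-2})$. The rest has norm at most $C(|\lambda|+u^2)$. So for large $B$ and small $\lambda$,
\[
\|V_0\|\leq C_0\eta,\qquad\|(1-\sP_1)Y_0\|\leq\eta,\qquad g_0=\lambda g(w)+O(\eta^2).
\]
Also $\delta_0>\eta$ at one end of the interval for $u$, and $\delta_0<-\eta$ at the other.

Put $y_m=\|Y_m\|+4^{-m}\|V_m\|$. By \eqref{eq:lin}, $V_{m+1}=R_\infty(\Pi V_m)+\sP_1Y_m+O(\vep)y_m$. We expand around $V_*(g_m)$ and use \eqref{eq:wick} for the coupling. This gives
\begin{align}
Y_{m+1}&=\sP_1Y_m+O(\vep)y_m,\label{eq:r1}\\
g_{m+1}&=g_m+\beta(g_m)+O\big(\|V_m\|(\|U_m\|+y_m)\big),\label{eq:r2}\\
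\|U_{m+1}\|&\leq O(\vep)(\|U_m\|+y_m)+C|g_m\beta(g_m)|.\label{eq:r3}
\end{align}
In the last line we used $\sg_\infty(U_m)=(\sg_\infty-\sg_m)(V_m)$ to bound $\sP_2U_m$.

Suppose that $|\delta_j|\leq\eta2^{-j}$ for all $j\leq m$. We claim that, for these $j$,
\begin{equation}\label{eq:ind}
\|V_j\|\leq C_0\eta,\qquad\|(1-\sP_1)Y_j\|\leq\eta2^{-j},\qquad\|U_j\|\leq C_0\eta2^{-j}+C|g_j|^3,
\end{equation}
where the cubic term is absent for $n\leq2$. We argue by induction. Equation \eqref{eq:r1} propagates the second bound and gives
\begin{equation}\label{eq:delta}
|\delta_{j+1}-\delta_j|\leq\tfrac14\eta2^{-j}.
\end{equation}
For $n\leq2$ we have $\beta=0$, so \eqref{eq:r2} gives $g_{j+1}-g_j=O(\eta^22^{-j})$. For $n\geq3$ we have $g_0\geq c\eta>0$, and we add $g_j\geq0.95^jg_0$ to the induction hypothesis. Then \eqref{eq:r2} and Lemma \ref{lem:beta3} give
\begin{equation}\label{eq:ratio}
\frac{g_{j+1}}{g_j}=1-\frac{(n-2)\log b}\pi\,g_j\,(1+O(g_j))+O(\eta\,0.6^j).
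\end{equation}
Hence $0.95\,g_j\leq g_{j+1}\leq2g_0$. In either case \eqref{eq:r3} propagates the third bound. The first follows from $V_j=V_*(g_j)+U_j+Y_j$.

Now classify $u$ by the sign of $\delta_m$ at the first $m$ with $|\delta_m|>\eta2^{-m}$, if there is one. By \eqref{eq:delta}, equality $|\delta_m|=\eta2^{-m}$ is followed by strict inequality with the same sign. So both classes are open. They are disjoint and contain the two ends of the interval. Hence some $u$ belongs to neither, and for this $u$ the bounds \eqref{eq:ind} hold for all $j$.

For $n\leq2$ the proposition follows. For $n\geq3$, \eqref{eq:ratio} shows that $g_m$ converges and that its limit cannot be positive. So $V_m\to0$.
\end{proof}

We fix this $u$, and hence $v$. We write $\cL_m=\cL_{m,V_m}$ and $\cL_*=\cL_{\infty,V_*}$. Then $\cL_m\to\cL_*$ in norm, at rate $2^{-m}$ if $n=2$.

\section{Scaling limits of interacting lattice fermions}\label{sec:scaling}

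\subsection{From the plane to the torus}

Let $\Lambda_m=a_m\Lambda$, with temporal length $\ell_m=a_m\ell$, where $a_{-1}=1$. A functional on the plane gives one on $\Lambda_m$ by evaluation on fields that obey the boundary conditions. For extensive functionals, the first point is restricted to a fundamental domain.

On $\Lambda_m$, the change of covariance \eqref{eq:split} produces a factor $\prod(1+z\chi(p))^{1/2}$, taken over all modes. Let $f_m$ be the logarithm of this factor per unit area in the plane, plus the density of the constant dropped in \eqref{eq:step}. Then $f_m=O(\lambda)$. Put
\[
\cF_m(U)=\log\mu_{C_m}[e^{V_m+U}]-|\Lambda_m|\sum_{j\geq0}b^{-2j}f_{m+j},\qquad
\langle F\rangle_m=\frac{\mu_{C_m}[e^{V_m}F]}{\mu_{C_m}[e^{V_m}]},
\]
with the integrals taken on $\Lambda_m$ and with $C_{-1}=G$. For $m\geq0$ these integrals are finite-dimensional. Let $m_\Lambda$ be the first index with $\ell_m\leq1$. By \eqref{eq:freq}, no modes are left at that scale.

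\begin{prop}[Finite-volume estimates]\label{prop:torus}
Let $A_1,\dots,A_s$ be anchored at points of $\Lambda_m$. Let $d$ be the minimum of $\ell_m$ and of the mutual distances of these points. Then
\begin{align}
|\langle A_1\cdots A_s\rangle_m|&\leq C(1+\ell_m)^C\prod_i\|A_i\|,\label{eq:t1}\\
\Big|\Big\langle\prod_iA_i\Big\rangle_m-\Big\langle\prod_i\cL_mA_i\Big\rangle_{m+1}\Big|&\leq C(1+\ell_m)^Ce^{-c\sqrt d}\prod_i\|A_i\|,\label{eq:t2}\\
|\cF_m(0)-\cF_{m+1}(0)|&\leq C|\lambda|(1+\ell_m)^Ce^{-c\sqrt{\ell_m}}.\label{eq:t3}
\end{align}
Here $m\leq m_\Lambda$ in \eqref{eq:t1} and $m<m_\Lambda$ in the other two bounds. In \eqref{eq:t1}, $\|A_i\|$ may be replaced by $|A_i|_{r/2}$ plus the modulus of the constant term. The constants depend on $s$ and $t$, but the allowed range of $\lambda$ does not. The same estimates hold along the constant trajectory of any small fixed point $V_*$, with $\|V_*\|$ in place of $|\lambda|$.
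\end{prop}

\begin{proof}
Let $\epsilon_i$ be commuting variables with $\epsilon_i^2=0$. Perform one step on $\Lambda_m$, starting from $V_m+\sum_i\epsilon_iA_i$ and using $z=z(V_m)$. This is an exact identity between Grassmann integrals. We claim that the new interaction is
\[
|\Lambda_m|f_m+V_{m+1}+\sum_i\epsilon_i\cL_mA_i+\sum_{I\subset\{1,\dots,s\}}\epsilon_IW_I ,
\]
where
\begin{equation}\label{eq:err}
|W_\emptyset|_r\leq C|\lambda|e^{-c\sqrt{\ell_m}},\qquad|W_I|_r\leq Ce^{-c\sqrt d}\prod_{i\in I}\|A_i\| .
\end{equation}
The constant terms obey the same bounds multiplied by $|\Lambda_m|$.

A term with two or more insertions has weight at least $e^{\sqrt d}$ in Lemma \ref{lem:single}. This proves \eqref{eq:err} for $|I|\geq2$.

For $|I|\leq1$, expand each tree line in \eqref{eq:tree} as a sum over periodic images. This lifts the term to the plane. It becomes the corresponding plane term, except that the Pfaffian contains the periodized covariance. Consider the set of all its points, including the anchor.
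\begin{itemize}
\item If this set has length above $\ell_m/2$, dropping the weight gains $e^{-\sqrt{\ell_m/2}}$ in both the torus term and the plane term.
\item Otherwise the entries of the two Pfaffians differ by $O(e^{-c\sqrt{\ell_m}})$. Interpolate linearly between the covariances and differentiate. For Pfaffians of size $j$, this bounds the difference by $Ce^{-c\sqrt{\ell_m}}j^2(\sqrt2\kappa)^{j-2}\leq C'e^{-c\sqrt{\ell_m}}(2\kappa)^j$.
\end{itemize}
The proof of Lemma \ref{lem:single} now applies. Poisson summation handles the factor $\prod(1+z\chi)^{1/2}$. This proves the claim.

By Lemmata \ref{lem:single} and \ref{lem:power}, the torus step is analytic on a small ball of the norm $|\cdot|_{r/2}$. It has a Lipschitz constant $C_1\geq1$ that does not depend on the torus, and it produces a constant of size $O(|\Lambda_m|)$. Put $\varrho_m=\varrho(2C_1)^{m-m_\Lambda}$ with $\varrho$ small. Since $\ell_m\geq b^{m_\Lambda-m-1}$, we have $|W_\emptyset|_r\leq\varrho_{m+1}/4$ for small $\lambda$. Thus the step maps the ball of radius $\varrho_m$ around $V_m$ into the ball of radius $\varrho_{m+1}$ around $V_{m+1}$.

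By downward induction from $m_\Lambda$, the function $\cF_m$ is analytic for $|U|_{r/2}<\varrho_m$ and bounded there by $C|\Lambda_m|$. Cauchy's estimates bound each of its derivatives on the ball of half that radius by a power of $2+\ell_m$. The cumulants of $\langle\cdot\rangle_m$ are the derivatives of $\cF_m$ at $0$, which gives \eqref{eq:t1}. Finally,
\[
\cF_m\Big(\sum_i\epsilon_iA_i\Big)=\cF_{m+1}\Big(\sum_i\epsilon_i\cL_mA_i+\sum_I\epsilon_IW_I\Big).
\]
Together with \eqref{eq:err}, this gives \eqref{eq:t2} and \eqref{eq:t3}.
\end{proof}

Let $M=M(N)$ be the first index with $Na_M\leq1$. \emph{Until Section \ref{sec:end}, we work along a subsequence on which $Na_M$ converges, and we pass to further subsequences freely.} Then $\Lambda_M$ converges to a torus $\Lambda_*$.

\begin{cor}[Convergence of partition functions]\label{cor:Z}
We have $Z_N(t,\theta)\to Z(t,\theta)=Z_{\rm free}(t,\theta)e^{\cF_*}$, where $Z_{\rm free}$ is the partition function of the free-fermion CFT. The quantity $\cF_*$ is $O(\lambda)$ and vanishes if $V_*=0$. For $n=2$, $t=2\pi$ and small $\theta$, the function $Z$ is invariant under $(\theta_0,\theta_1)\mapsto(\theta_1,-\theta_0)$.
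\end{cor}

\begin{proof}
By \eqref{eq:t3}, $\cF_{-1}(0)-\cF_{M-j}(0)\to0$ as $j\to\infty$, uniformly in $N$. For fixed $j$, the finite-dimensional integral $\cF_{M-j}(0)$ converges as $N\to\infty$ to the same expression for $V_*$ on $b^j\Lambda_*$. Let $\cF_*$ be the limit of these expressions as $j\to\infty$. It is $O(\lambda)$ by \eqref{eq:t3}, and it is invariant under rotations of the torus.

The partition function of the free chain is an explicit product. After removal of its bulk term, it converges to $Z_{\rm free}$, which has the stated invariance \cite{DMS}. This proves the claim with some constant $e$ in place of $e_\infty$ in \eqref{eq:modes}. Convergence to a positive limit for all $t\in(0,2\pi]$ forces the lowest eigenvalue to stay bounded. Hence $e=e_\infty$.
\end{proof}

\subsection{Scaling fields}

We use two kinds of \emph{sectors}. Each is a space of $\sigma$-even anchored functionals modulo constants, with a lowest dimension $\Delta$. We write $\cE$ for the range of $\pi_\Delta$ in the sector.
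\begin{itemize}
\item The \emph{singlet sector} consists of the $O(n)$-invariant functionals. Here $\Delta=2$, and $\cE$ is spanned by the four monomials $\psi_\omega\cdot D_{\omega'}\psi_\omega$ and, if $n\geq2$, by $(\psi_+\cdot\psi_-)^2$.
\item A \emph{current sector} consists of the functionals that transform like $\gamma^a\gamma^{a'}$ under the corresponding subgroup $O(2)\times O(n-2)$. Here $\Delta=1$, and $\cE$ is spanned by the two monomials $i\psi^a_\omega\psi^{a'}_\omega$.
\end{itemize}
Let $B_m$ be $b^\Delta\cL_m$ followed by the projection onto the $\sigma$-even part. On each sector, $B_m=\pi_\Delta+O(\vep)$ and $B_m\to B_*=b^\Delta\cL_*$. Let $\cE_*$ be the spectral subspace of $B_*$ for its spectrum near $1$. It has the same dimension as $\cE$. On the complementary spectral subspace, $\|B_*^j\|\leq C4^{-j}$.

\begin{defn}[Fields]
A \emph{field} is an element $O$ of one of the spaces $\cE_*$. Its constant term is fixed by requiring $\cL_*^jO\to0$. For distinct points of $\Lambda_*$ we put
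\[
\lla O_1(y^1)\cdots O_s(y^s)\rra=\lim_{j\to\infty}\Big\langle\prod_i\tau_{b^jy^i}\cL_*^{-j}O_i\Big\rangle ,
\]
where the expectation is taken with $V_*$ on $b^j\Lambda_*$. A field is \emph{null} if all correlation functions containing it vanish.
\end{defn}

By \eqref{eq:t2} the limit exists, locally uniformly in the points.

To connect lattice observables with fields, we must remove their staggered parts. Let $A$ be anchored at scale $0$, smooth under translations, and with the flavor symmetry of a sector. A lattice observable gives such a functional after the step $\cL_{-1}$. Put
\[
\tilde A=2^{-4}\big(1+\sigma\tau_{(0,a_0)}\big)^4A,\qquad\tilde A_m=\cL_{m-1}\cdots\cL_0\tilde A .
\]
For a lattice observable, $\tilde A$ is a weighted average of five consecutive translates. This multiplies the $k$-th Fourier mode by $1+O(1/N)$ and leaves the zero mode unchanged. Let $\Phi_m=B_{m-1}\cdots B_0|_\cE$.

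\begin{lemma}[Leading terms]\label{lem:leading}
There are a number $\langle A\rangle_\infty$ and an element $[A]\in\cE$, both linear in $A$, such that $\tilde A_m\to\langle A\rangle_\infty$ and
\[
b^{\Delta m}\tilde A_m=\Phi_m[A]+O(4^{-m})\quad\text{modulo constants.}
\]
As $\lambda\to0$, the element $[A]$ tends to the $\sigma$-even part of $\pi_\Delta\mu_{C_0}A$.

Let $A^{(N)}$ be linear combinations of finitely many such functionals, with coefficients $O(2^M)$, and suppose that $\Phi_M[A^{(N)}]$ is bounded. Then a subsequence of $\Phi_M[A^{(N)}]$ converges to a field $O$. Along it, the correlation functions of
\[
b^{\Delta M}\big(\tilde A^{(N)}-\langle A^{(N)}\rangle_\infty\big)
\]
converge to those of $O$. The convergence is locally uniform at distinct points and holds jointly for any number of such sequences.
\end{lemma}

\begin{proof}
The flow commutes with the lattice translation. So the $\sigma$-odd part of $\tilde A_m$ is a fourth difference, with step $a_m$, of a functional of norm $O(2^m)$. By Lemma \ref{lem:power} it is $O(2^ma_m^4)$. Hence the even part $x_m$ of $b^{\Delta m}\tilde A_m$ satisfies $x_{m+1}=B_mx_m+O(4^{-m})$.

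Write $\pi=\pi_\Delta$. Since $B_m=\pi+O(\vep)$, induction shows that, for $0\neq c\in\cE$,
\begin{equation}\label{eq:cone}
\|(1-\pi)\Phi_mc\|\leq\|\pi\Phi_mc\|,\qquad0.9\leq\frac{\|\pi\Phi_{m+1}c\|}{\|\pi\Phi_mc\|}\leq1.1 .
\end{equation}
Decompose $x_m=\Phi_mc_m+x_m'$ with $\pi x_m'=0$. Then both $x'_{m+1}$ and $\Phi_{m+1}(c_{m+1}-c_m)$ are bounded by $O(\vep)\|x_m'\|+O(4^{-m})$. So both are $O(4^{-m})$. By \eqref{eq:cone}, $c_m$ converges to an element $[A]$ with the stated error. The constant generated in step $m$ is $O(1.1^mb^{-\Delta m})$, so the constant terms converge as well.

All these bounds are uniform in $\lambda$, which gives continuity at $\lambda=0$. At $\lambda=0$, the quantity $\pi\mu_{C_m}x_m$ is independent of $m$ and $\Phi_m$ is the identity. This identifies $[A]$.

For the second part, \eqref{eq:cone} bounds $\Phi_{M-j}[A^{(N)}]$ by $C\,0.9^{-j}$. For fixed $j$, we have
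\[
\Phi_M[A^{(N)}]=B_*^j\Phi_{M-j}[A^{(N)}]+o(1).
\]
Hence the component outside the finite-dimensional space $\cE_*$ tends to zero, and a subsequence converges to some $O\in\cE_*$. The same argument at scale $M-j$ shows that the normalized and centered functional converges there to $\cL_*^{-j}O$. Its norm is at most $C(4b^\Delta)^j$.

By \eqref{eq:t2}, we may therefore compute correlation functions at scale $M-j$, with an error that tends to zero as $j\to\infty$, uniformly in $N$. For fixed $j$ they are finite-dimensional integrals, which depend continuously on their data.
\end{proof}

We say in this situation that $A^{(N)}$ \emph{converges to} $O$.

\begin{lemma}[Equations of motion]\label{lem:null}
The singlet fields contain a two-dimensional subspace $\cN$ of null fields with the following properties.
\begin{enumerate}
\item Modulo $\cN$, every field is a limit of lattice observables.
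\item Let $A$ be an $O(n)$-invariant lattice observable. There are numbers $s_N\in(0,1]$, with limit $s$, and a singlet field $O$ such that the correlation functions of $s_NN^2(\tilde A-\langle A\rangle_\infty)$ converge to those of $O$. Moreover, $s>0$ or $O\notin\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\check\chi$ be the inverse Fourier transform of $\chi$. Define the odd anchored functional
\[
\Xi^a_\omega=\Big(D^{(0)}_\omega\psi^a_\omega-\check\chi*\frac{\delta V_0}{\delta\psi^a_\omega}\Big)(0).
\]
Gaussian integration by parts gives $\langle\Xi^a_\omega F\rangle_0=\langle(\check\chi*\delta F/\delta\psi^a_\omega)(0)\rangle_0$. Take $F=\psi^{a'}_\omega(0)A_1\cdots A_s$. If the derivative acts on $\psi^{a'}_\omega(0)$, it gives a fixed constant, up to $O(e^{-c\sqrt d})$. If it acts on $A_i$, the product of the result with $\psi^{a'}_\omega(0)$ has plain norm at most $Ce^{-c\sqrt d}\|A_i\|$ at radius $r/2$. By \eqref{eq:t1},
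\begin{equation}\label{eq:null}
\big|\big\langle\big(\Xi^a_\omega\psi^{a'}_\omega(0)-\text{const}\big)A_1\cdots A_s\big\rangle_0\big|\leq C(1+\ell_0)^Ce^{-c\sqrt d}\prod_i\|A_i\| .
\end{equation}

Put $E_\omega=\Xi_\omega\cdot\psi_\omega(0)-\text{const}$. At macroscopic distances, its correlation functions decay faster than any power of $N$. As $\lambda\to0$, $[E_\omega]$ tends to $(D_\omega\psi_\omega)\cdot\psi_\omega$. So $[E_+]$ and $[E_-]$ are linearly independent. Let $\cN$ be a limit point of the planes $\Phi_M\operatorname{span}\{[E_+],[E_-]\}$. By \eqref{eq:cone} and Lemma \ref{lem:leading}, it consists of null fields.

At $\lambda=0$, the leading terms of lattice observables span all monomials in $\cE$ that have no time derivative. So for small $\lambda$, finitely many of them span $\cE$, together with $[E_\pm]$ in the singlet case. With \eqref{eq:cone}, this proves the first assertion.

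For the second, subtract from $A$ the combination of $E_\pm$ that minimizes the norm of $\pi_2\Phi_M[\,\cdot\,]$. Let $\nu_N$ be the minimum, and put $s_N=\min(1,\nu_N^{-1})$. Lemma \ref{lem:leading} applies, and $N^2b^{-2M}$ has a positive limit. If $s=0$, then $\pi_2O$ has positive distance from $\pi_2\cN$.
\end{proof}

\subsection{The limit Hilbert space}

We rescale $\Lambda_*$ to spatial length $2\pi$ and temporal length $t$. Fix the NS or the R boundary condition.

\begin{lemma}[Fields as forms]\label{lem:forms}
There are a Hilbert space $\cH'$ and a self-adjoint operator $H'$ with discrete spectrum such that the eigenvalues of $H^{(N)}_0$ converge to those of $H'$, with multiplicity. Each field $O$ has modes $O_k$, which are sesquilinear forms on the finite-energy vectors, with the following properties.
\begin{enumerate}
\item Correlation functions at distinct times are the time-ordered Gibbs expectations of $O(y)=\sum_ke^{iky_1}e^{y_0H'}O_ke^{-y_0H'}$, mode by mode.
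\item If the correlation functions of lattice observables $A_x^{(N)}$ converge to those of $O$ as in Lemmata \ref{lem:leading} and \ref{lem:null}, then the matrix elements of $N^{-1}\sum_xe^{-2\pi ikx/N}A^{(N)}_x$ converge to those of $O_k$.
\item A linear relation between modes holds as soon as it holds inside all correlation functions.
\end{enumerate}
\end{lemma}

\begin{proof}
Corollary \ref{cor:Z} and the continuity theorem for Laplace transforms give the convergence of the eigenvalues. Identify an ordered eigenbasis of $H^{(N)}_0$ with the first vectors of the standard basis of $\cH'=\ell^2(\mathbb N)$. Then $e^{-sH^{(N)}_0}\to e^{-sH'}$ in trace norm for every $s>0$.

Let $A^{(N)}_k$ be a Fourier mode of a convergent sequence of lattice observables. Hermitian conjugation commutes with the flow, so the adjoint sequence converges to the conjugate field. For $s\leq\pi/2$, the squared Hilbert--Schmidt norm of
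\[
e^{-sH^{(N)}_0}A^{(N)}_ke^{-sH^{(N)}_0}
\]
is $Z_N(4s)$ times a two-point function. It is therefore bounded. Along a subsequence all matrix elements converge. The displayed operators then converge in trace norm for every $s>0$, because part of each exponential can be split off.

Do this for approximants of a basis of the fields modulo $\cN$, which exist by Lemma \ref{lem:null}. This defines the modes and proves the first assertion. The other two follow because a form vanishes if its two-point function with its adjoint vanishes.
\end{proof}

\section{Approximation of conformal symmetries}\label{sec:conf}

Our first aim is to find singlet fields $X_+$, $X_-$ and, for $n\geq2$, $X_0$ with modes
\begin{equation}\label{eq:basis}
(X_+)_k=L_k-\tfrac c{24}\delta_{k,0},\qquad(X_-)_k=\overline L_{-k}-\tfrac c{24}\delta_{k,0},\qquad(X_0)_k=\sum_{a<a'}\sum_lJ^{aa'}_{k+l}\overline J^{aa'}_l .
\end{equation}
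For each $k$ these forms are linearly independent. The singlet space $\cE_*$ has dimension five, or four if $n=1$. So these fields will be a basis of it modulo $\cN$.

\subsection{The free fixed point}

\begin{lemma}[The limit for $n\neq2$]\label{lem:free}
For $n\neq2$, there is a unitary identification of $(\cH',H')$ with $(\cH,H)$ under which the fields become the corresponding Wick monomials of the free Majorana fields. In particular, fields with the modes \eqref{eq:basis} exist.
\end{lemma}

\begin{proof}
Since $V_*=0$, the fields are the monomials in $\cE$, Wick ordered with respect to the plane. By Wick's rule, their correlation functions are those of the free CFT. By Corollary \ref{cor:Z}, the partition functions agree as well.

Expand the traces of Lemma \ref{lem:forms} as Dirichlet series in the time differences. By uniqueness of the coefficients, all words in the modes and the eigenprojections have the same traces on $\cH'$ and on $\cH$. Finite-dimensional $*$-representations with equal traces are unitarily equivalent. This gives an equivalence below each energy $E$, and compactness of the unitary groups gives one for all $E$ at once.

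The fields $X_\pm$ and $X_0$ are multiples of the Wick monomials $\psi_\pm\cdot D_\mp\psi_\pm$ and $(\psi_+\cdot\psi_-)^2$, see \cite{DMS}.
\end{proof}

\subsection{The interacting fixed points}

Let $n=2$. The map $B_*$ commutes with rotations. So the current fields have a basis of eigenvectors $J_\pm$ that transform like $i\psi^1_\pm\psi^2_\pm$ and are exchanged by the reflection.

The functional $\int\tau_yJ_+\,dy$ is a nonzero eigenvector of $b^{-1}\cL_*$ in $\mathcal C$, with the same eigenvalue as $J_+$. By Proposition \ref{prop:line}, $B_*J_\pm=J_\pm$. Since $B_m-B_*=O(2^{-m})$, it follows that $\Phi_m$ converges in this sector, uniformly in $\lambda$.

Let $j_x=i[H^{(N)},\sum_{x'>x}\rho_{x'}]$ be the charge current, where only the terms crossing the bond $(x,x+1)$ are kept. By reflection symmetry and Lemma \ref{lem:leading}, we can normalize $J_\pm$ so that
\begin{equation}\label{eq:rhoj}
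N\tilde\rho\to J_++J_-,\qquad N\tilde\jmath/v\to\alpha(J_+-J_-),
\end{equation}
where $\alpha\to1$ as $\lambda\to0$. From now on $z=y_0-iy_1$ denotes the complex coordinate.

\begin{lemma}[Chirality]\label{lem:hol}
In all correlation functions, $J_+$ is holomorphic in $z$ and $J_-$ is antiholomorphic, away from the other insertions.
\end{lemma}

\begin{proof}
Consider the rotation-invariant elements of the current sector. On them $\pi_1=0$, and the range of $\pi_2$ is spanned by the two monomials $D_\omega(\psi^1_\omega\psi^2_\omega)$. So $B=b^2\cL_*$ equals $\pi_2+O(\vep)$ there. Let $\sP$ be its spectral projection for the spectrum near $1$, which has rank two. Elements of the range of $\sP$ have correlation functions defined as for fields. The derivative $D_\omega J_\omega$ with respect to the anchor is rotation invariant and fixed by $B$, so it lies in this range. It suffices to show that the whole range is null.

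Define $\Xi^a_\omega$ as in Lemma \ref{lem:null}, but with $D_\omega$ and $V_*$. Put $E'_\omega=\Xi^1_\omega\psi^2_\omega(0)-\Xi^2_\omega\psi^1_\omega(0)$. This equals $D_\omega(\psi^1_\omega\psi^2_\omega)+O(\lambda)$. Hence $\sP E'_+$ and $\sP E'_-$ span the range of $\sP$.

Fix the other insertions, and let $F(O)$ be the correlation function with $O$ inserted. Insert $b^{2j}E'_\omega$ on the torus $b^j\Lambda_*$. By \eqref{eq:null}, the result decays faster than exponentially in $j$. By \eqref{eq:t1} and \eqref{eq:t2}, it equals $F(B^j\sP E'_\omega)+O(4^{-j})$. So $F(B^j\sP E'_\omega)=O(4^{-j})$. This sequence is an exponential polynomial in $j$ with bases near $1$. It therefore vanishes identically.
\end{proof}

\begin{lemma}[Operator products]\label{lem:ope}
There is a constant $K$, which does not depend on the torus or on the subsequence and tends to $1$ as $\lambda\to0$, with the following property. In all correlation functions,
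\[
J_+(y)J_+(0)-\frac K{z^2},\qquad J_-(y)J_-(0)-\frac K{\bar z^2},\qquad J_+(y)J_-(0)
\]
extend regularly to $y=0$. Their values there are given by singlet fields, which we call $2KX_+$, $2KX_-$ and $X_0$.
\end{lemma}

\begin{proof}
We use the units of $\Lambda_*$ before rescaling. For $|y|=1$, put $O_j=b^{2j}J_{\omega'}\,\tau_{b^jy}J_\omega$, anchored at $0$. This is a singlet of norm at most $Cb^{2j}\exp(b^{j/2})$.

The difference $\cL_*O_{j+1}-O_j$ consists of the truncated expectations that contain both factors. Their weight includes both anchors, while $S$ needs only the square root of the weight. So the difference has norm at most $Cb^{2j}\exp(-cb^{j/2})$. Since $\|\cL_*\|\leq2$, the limit $O(y)=\lim_j\cL_*^jO_j$ exists, uniformly on the unit circle.

Decompose $O(y)=c(y)+O'(y)+O''(y)$. Here $c(y)$ is a constant, $O'(y)$ is a singlet field, and $\|(b^2\cL_*)^jO''(y)\|\leq C4^{-j}$. Let $\mathcal X$ be a product of fields at points other than $0$. For large $j$ we claim that
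\begin{equation}\label{eq:ope}
\lla J_\omega(b^{-j}y)J_{\omega'}(0)\mathcal X\rra=b^{2j}c(y)\lla\mathcal X\rra+\lla(B_*^jO'(y))(0)\,\mathcal X\rra+O(4^{-j}).
\end{equation}
Indeed, on $b^i\Lambda_*$ with $i\geq j$, the two currents form the single insertion $b^{2j}O_{i-j}$. Its norm is at most $Cb^{2i}\exp(b^{(i-j)/2})$. For large $j$, this is dominated by the decay $\exp(-cb^{i/2})$ in \eqref{eq:t2}. So we may replace it by the insertion $b^{2j}O(y)$ on $b^j\Lambda_*$, with an error that decays faster than exponentially. The contribution of $O''(y)$ is $O(4^{-j})$, by \eqref{eq:t1} and \eqref{eq:t2} on the remaining scales. This proves \eqref{eq:ope}.

The middle term of \eqref{eq:ope} is $O(1.1^j)$. For $\omega=\omega'=+$, rotation covariance gives $c(y)=c_+z^{-2}$. After subtraction of this pole, we have a holomorphic function on a punctured disc that is $o(1/|z|)$ on the circles $|z|=b^{-j}$. Its singularity is removable. The case $\omega=\omega'=-$ follows by reflection. For $\omega\neq\omega'$, the function $c(y)$ is constant. The mean of a holomorphic function over a circle does not depend on the radius, so $c=0$. The singularity is again removable.

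By \eqref{eq:ope}, the value at $0$ is a pointwise limit of correlation functions of singlet fields. These form a finite-dimensional space, so the limit belongs to it.

Finally, $K$ is determined by $c_+$ and by $\lim_m\Phi_m[\rho]$, which are both defined in the plane. They tend to their free values as $\lambda\to0$, and the free value of $K$ is $1$.
\end{proof}

Write $J_k=(J_+)_k$ and $\overline J_k=(J_-)_{-k}$. Lemmata \ref{lem:forms} and \ref{lem:hol} give
\begin{equation}\label{eq:HJ}
[H',J_k]=-kJ_k,\qquad[H',\overline J_k]=-k\overline J_k .
\end{equation}
In particular these forms are operators that preserve the finite-energy vectors, and the argument of Lemma \ref{lem:forms} applies to their products. Moving one contour of integration past another and using Lemma \ref{lem:ope}, we obtain
\begin{equation}\label{eq:heis}
[J_k,J_l]=[\overline J_k,\overline J_l]=Kk\delta_{k+l,0},\qquad[J_k,\overline J_l]=0 .
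\end{equation}
The continuity equation $i[H^{(N)},\rho_x]=j_{x-1}-j_x$ passes to the limit. Comparing it with \eqref{eq:HJ} gives $\alpha=1$ in \eqref{eq:rhoj}. Hence $J_k^*=J_{-k}$, $\overline J_k^*=\overline J_{-k}$ and $K>0$. As $H'$ is bounded below and has discrete spectrum, $\cH'$ is a direct sum of Fock modules.

Define $L_k$ and $\overline L_k$ on $\cH'$ by the quadratic formula below \eqref{eq:charges}. Since
\[
\sum_{k>0}ke^{-kz}=z^{-2}-\tfrac1{12}+O(z^2),
\]
the fields of Lemma \ref{lem:ope} have the modes \eqref{eq:basis} with $c=1$.

\subsection{Convergence of the KS approximants}

We return to general $n$.

\begin{thm}[The limit of the energy density]\label{thm:KS}
In the sense of matrix elements on $\cH'$,
\[
H^{(N)}_k\to L_k+\overline L_{-k}-\tfrac c{12}\delta_{k,0},\qquad P^{(N)}_k\to L_k-\overline L_{-k}.
\]
In particular, $H'=L_0+\overline L_0-c/12$.
\end{thm}

\begin{proof}
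The Gibbs expectation of $H^{(N)}_0$ is bounded, so $\langle h\rangle_\infty=e_\infty$. By reflection symmetry, $\langle j^E\rangle_\infty=0$.

Apply Lemma \ref{lem:null} to $A=h_0/2\pi v$. The limit field is
\[
O=\alpha_+X_++\alpha_-X_-+\alpha_0X_0\pmod{\cN},
\]
and $s_NH^{(N)}_k\to O_k$ by Lemma \ref{lem:forms}. For $k=0$ this reads
\begin{equation}\label{eq:zero}
sH'=\alpha_+\big(L_0-\tfrac c{24}\big)+\alpha_-\big(\overline L_0-\tfrac c{24}\big)+\alpha_0(X_0)_0 .
\end{equation}
We claim that $\alpha_\pm=s$ and $\alpha_0=0$. For $n\neq2$ this follows from $H'=H$ and linear independence. For $n=2$, take the commutator of \eqref{eq:zero} with $J_1$. By \eqref{eq:HJ} and \eqref{eq:heis}, this gives $sJ_1=\alpha_+J_1+\alpha_0K\overline J_{-1}$. The commutator with $\overline J_1$ is analogous, and the claim follows.

If $s=0$, then $O\in\cN$, which Lemma \ref{lem:null} excludes. So $s>0$, and division by $s_N$ proves the first limit.

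Now apply Lemma \ref{lem:null} to $j^E_0/2\pi v^2$, with new $s_N$ and $O$. For $k\neq0$, the continuity equation $i[H^{(N)},h_x]=j^E_{x-1}-j^E_x$ gives
\[
kP^{(N)}_k=(1+O(1/N))\,[H^{(N)}_k,H^{(N)}_0].
\]
Between eigenvectors, the commutator only multiplies the matrix elements by a difference of eigenvalues. So $P^{(N)}_k\to L_k-\overline L_{-k}$ for $k\neq0$. By linear independence, $O=s(X_+-X_-)$ modulo $\cN$. Again $s>0$, and the limit for $k=0$ follows.
\end{proof}

\subsection{The charges of the Thirring model}

For $n=2$, it remains to determine which Fock modules occur.

\begin{prop}[The charge lattice]\label{prop:charges}
For $n=2$, the space $\cH'$ contains exactly the modules \eqref{eq:charges}, each of them once. Moreover, $K=1+\lambda g(w)/\pi+O(\lambda^2)$.
\end{prop}

\begin{proof}
We start with the NS sector. The charge $Q=J_0+\overline J_0$ has integer spectrum, because its lattice version has integer spectrum and commutes with $H^{(N)}$. Put $W=J_0-\overline J_0$, and let $m_Q(W)$ be the multiplicity of the Fock module with these charges. By reflection symmetry, $m_Q$ is even.

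\emph{Step 1: dependence on the twist.} We claim that
\begin{equation}\label{eq:twist}
Z(t,\theta)=\Tr_{\cH'}e^{i\theta_0Q}e^{-t(H'+\vartheta W+K\vartheta^2)},\qquad\vartheta=\theta_1/2\pi .
\end{equation}
By a gauge transformation, the twist $\theta_1$ can be distributed over the bonds in any way.

First distribute it uniformly, and let $\theta_1$ be complex and bounded. The Hermitian part of $H^{(N)}_0$ then differs from its value at $\operatorname{Re}\theta_1$ by an operator of bounded norm. Since $\|e^{-A}\|_1\leq\Tr e^{-\operatorname{Re}A}$, the entire functions $\theta_1\mapsto Z_N$ are locally uniformly bounded. So it suffices to compare Taylor coefficients.

To compute the $s$-th derivative, distribute the twist over $s$ macroscopically separated places $x_1,\dots,x_s$, with the weights that define $\tilde\jmath$. Differentiate once at each place. By \eqref{eq:rhoj}, $\partial_\vartheta^sZ/Z$ at $\vartheta=0$ is, up to the choice of orientation, the expectation of
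\[
\prod_{i=1}^s\int_0^t(J_+-J_-)(y_0,x_i)\,dy_0 .
\]
Each factor is $tW$ plus an oscillator part. In the Gibbs state, the oscillator parts are centered, Gaussian and independent of the charges. By \eqref{eq:HJ} and \eqref{eq:heis}, their covariance for $x_i\neq x_j$ is
\[
2Kt\sum_{k\neq0}e^{ik(x_i-x_j)}=-2Kt ,
\]
with the sum understood as a distribution. These are the Taylor coefficients of \eqref{eq:twist}.

By Theorem \ref{thm:KS}, the lowest energy in a module is $(Q^2+W^2)/4K-\frac1{12}$. So the twist in \eqref{eq:twist} replaces $W$ by $W+2K\vartheta$. But $Z$ has period one in $\vartheta$. By uniqueness of Fourier and Laplace transforms, $m_Q$ has period $2K$.

\emph{Step 2: rotating the torus.} Put $\nu_Q(l)=\sum_{0\leq W<2K}m_Q(W)e^{i\pi lW/K}$, which is even in $l\in\Z$. Poisson summation gives
\[
Z(2\pi,\theta)=\text{const}\sum_{Q,l\in\Z}\nu_Q(l)\,e^{-\pi(Q^2+l^2)/2K}\,e^{i\theta_0Q+i\theta_1l}.
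\]
This is analytic in $\theta$. The invariance in Corollary \ref{cor:Z} therefore implies
\begin{equation}\label{eq:dual}
\nu_Q(l)=\nu_l(Q).
\end{equation}

\emph{Step 3: the lowest levels.} In the free theory, $H+\frac1{12}$ has the simple eigenvalue $0$, and its next eigenvalue is $\frac12$. By Corollary \ref{cor:Z}, for small $\lambda$ the operator $H'+\frac1{12}$ has exactly one eigenvalue below $\frac25$, and it is close to $0$. Also $K$ is close to $1$.

It follows that the lowest state has $Q=0$. Each coset of $2K\Z$ in the support of $m_0$ contributes an eigenvalue at most $K/4<\frac25$. So there is a single coset, with multiplicity one. By symmetry it is $2K\Z$ or $K+2K\Z$, and only the first gives an eigenvalue close to $0$. Thus $\nu_0\equiv1$.

By \eqref{eq:dual}, $\nu_Q(0)=1$ for all $Q$. So each $m_Q$ is the indicator function of $2K\Z$ or of $K+2K\Z$. For $Q=1$, the first option would give a second eigenvalue $1/4K<\frac25$. Hence $\nu_1(l)=(-1)^l$, and \eqref{eq:dual} gives $\nu_Q(1)=(-1)^Q$. This is \eqref{eq:charges} for the NS sector.

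In the R sector, \eqref{eq:twist} at $\theta_1=\pi$ gives the joint spectrum of $Q$ and the Hamiltonian. Together with Theorem \ref{thm:KS} and the evenness of the multiplicities, this gives \eqref{eq:charges} there as well.

\emph{Step 4: the value of $K$.} Proposition \ref{prop:torus} also holds along $V_*(g)$ for small complex $g$, so $\cF_*$ is analytic in $g$. Its derivative at $g=0$ is the free expectation of $\int(\psi_+\cdot\psi_-)^2$, which is $\frac t\pi\langle J_0\overline J_0\rangle$. On the other hand, \eqref{eq:charges} gives $\partial_K\log Z=t\langle J_0\overline J_0\rangle$ at $K=1$. This expectation is nonzero for $\theta_1=0$ and small $\theta_0\neq0$. Hence $K=1+g_*/\pi+O(g_*^2)$, and Proposition \ref{prop:flow} completes the proof.
\end{proof}

\subsection{Proofs of the main results}\label{sec:end}

\begin{lemma}[Convergence of the currents]\label{lem:cur}
The Fourier modes of $i\gamma^a_x\gamma^{a'}_x$ converge on $\cH'$ to $J^{aa'}_k+\overline J^{aa'}_{-k}$.
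\end{lemma}

\begin{proof}
For $n=2$ this is \eqref{eq:rhoj}. Let $n\geq3$. The leading term of $i\gamma^a\gamma^{a'}$ is nonzero for small $\lambda$. By \eqref{eq:cone}, Lemma \ref{lem:leading} and reflection symmetry, there are $s_N>0$ such that $s_N$ times the $k$-th mode converges to $\alpha(J^{aa'}_k+\overline J^{aa'}_{-k})$, with $\alpha\neq0$. By $O(n)$-symmetry, $s_N$ and $\alpha$ can be taken to be the same for all pairs $a,a'$.

The lattice zero modes commute with $H^{(N)}$, so their $\mathfrak{so}(n)$ commutation relations pass to the limit. The operators $J^{aa'}_0+\overline J^{aa'}_0$ satisfy the same relations. This forces $s_N\to\alpha$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}]
By Lemma \ref{lem:free}, Theorem \ref{thm:KS}, Proposition \ref{prop:charges} and Lemma \ref{lem:cur}, every sequence of ring sizes has a subsequence along which the eigenvalues, the KS approximants and the currents converge. Up to unitary equivalence, the limit is always the same CFT, because $v$ and $K$ do not depend on the subsequence. This proves Theorem \ref{thm:A}.

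Fix $E$ and $k_0$. For large $N$, consider the unitaries $\one_E\cH\to\one^{(N)}_E\cH_N$ that map each eigenspace of $H$ onto the span of the corresponding eigenvectors of $H^{(N)}_0$. Minimize over these unitaries the norm of the error in the compressed modes with $|k|\leq k_0$. By the previous paragraph, the minimum tends to zero along the full sequence. Letting $E$ and $k_0$ grow slowly enough with $N$ gives the isometries $I_N$. This proves Theorem \ref{thm:B} and the first part of Theorem \ref{thm:C}.

For fixed $E$, we now have $I_N^*L^{(N)}_E(f)I_N\to\one_EL(f)\one_E$ in norm. So products and exponentials converge to those of the compressed generators. On a finite-energy vector, a product of compressed generators equals the uncompressed product once $E$ is large. Moreover, $L(f)$ is essentially self-adjoint on the finite-energy vectors \cite{GW}. Hence $\one_EL(f)\one_E\to L(f)$ in the strong resolvent sense, and the exponentials converge strongly. The same applies to $\overline L(f)$.
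\end{proof}

\end{document}
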